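# A massive random walk for the critical random-cluster model with $q>4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beffara and Duminil-Copin computed the correlation length of the planar Ising model in every direction by showing that a loop observable is massive harmonic. We prove an analogous result for the critical random-cluster model on $\mathbb Z^2$ with cluster weight $q>4$. In every direction, connection probabilities for the free measure decay at twice the rate of the Green function of an explicit massive random walk. This determines the Wulff shape of the Potts model at its first-order transition, as predicted by Fujimoto. We also prove Baxter's formulas for the jump of the magnetization and for the latent heat.

## Introduction

The $q$-state Potts model on $\mathbb Z^2$ is the standard example of a system whose phase transition changes order with $q$. Its random-cluster representation is critical at $p_c=\sqrt q/(1+\sqrt q)$ [6]. Baxter [1] predicted that the transition is discontinuous exactly when $q>4$. Continuity for $1\le q\le4$ was proved in [11]. Discontinuity for $q>4$ was proved by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [10], and again by Ray and Spinka [20].

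For $q>4$, the free and wired critical measures $\phi^0$ and $\phi^1$ therefore differ. The first one has a positive inverse correlation length
$$\tau(a):=\lim_{n\to\infty}-\frac1n\log\phi^0(0\leftrightarrow na),\qquad a\in\mathbb Z^2\setminus\{0\}.$$
Its value on the diagonal was predicted by Buffenoir and Wallon [7] and established in [10]. Fujimoto [12] predicted the dependence on the direction, and found that the Wulff shape should be a dilate of an Ising Wulff shape.

Recent rigorous work describes the fluctuations of interfaces [9] and shows that the shape becomes round as $q\downarrow4$ [18]. To our knowledge, however, $\tau$ has not been determined off the diagonals for any $q>4$, not even along the axes. Our main result determines it everywhere. Throughout, we write
$$\sqrt q=2\cosh\lambda,\qquad t=e^{-\lambda}\in(0,1),\qquad \mu=2\sqrt t\,\prod_{j\ge1}\Big(\frac{1+t^{4j}}{1+t^{4j-2}}\Big)^2 .$$

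**Theorem 1.** *For every $q>4$ and every $a=(a_1,a_2)\in\mathbb Z^2\setminus\{0\}$,*
$$\tau(a)=2a_1\operatorname{arcsinh}(sa_1)+2a_2\operatorname{arcsinh}(sa_2),$$
*where $s>0$ is determined by*
$$\sqrt{1+(sa_1)^2}+\sqrt{1+(sa_2)^2}=\mu+\mu^{-1}.$$

Equivalently, the Wulff shape of $\tau$ is
$$\{z\in\mathbb R^2:\ \cosh(z_1/2)+\cosh(z_2/2)\le\mu+\mu^{-1}\}.$$
In particular, $\tau(1,0)=2\operatorname{arccosh}(\mu+\mu^{-1}-1)$, while $\tau(1,1)=-4\log\mu$ is the value found in [10]. The function $\tau/2$ is the decay rate of the Green function of a simple random walk that survives each step with probability
$$m:=2/(\mu+\mu^{-1}).$$

The size of the discontinuity is the subject of two older predictions. Baxter obtained the latent heat [1] and the jump of the magnetization [2] by transfer-matrix computations that rest on unproved assumptions. We are not aware of earlier proofs of these formulas.

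**Theorem 2.** *For every $q>4$ and every edge $e$,*
$$\phi^1(0\leftrightarrow\infty)=\prod_{j\ge1}\frac{1-t^{4j-2}}{1+t^{4j}},\qquad \phi^1(e\text{ open})-\phi^0(e\text{ open})=\tanh\frac\lambda2\,\prod_{j\ge1}\tanh^2(j\lambda).$$

For integer $q$, the first quantity is the jump of the Potts magnetization. The second, multiplied by $2/p_c$, is the latent heat per site.

Theorem 1 is the analog of a result of Beffara and Duminil-Copin [5], and the random walk representation in Lemma 2.3 is modeled on theirs. They weight an interface of the $q=2$ model by its winding, show that the resulting observable is massive harmonic off criticality, and represent it by a killed random walk. This explained an observation of Messikh [19]. For $q\ne2$, the argument of their observable is no longer fixed, and its local relations do not determine it.

We instead roll the lattice into a cylinder of period $na$ and give weight $2\cosh y$ to the loops that wind around it. These loops proliferate when $y$ exceeds $n\tau(a)/2$. Below the threshold, the leading term of their free energy is a massive harmonic function *of the period*. Its random walk representation locates the threshold a second time, and Theorem 1 follows. Theorem 2 comes from reweighting the loops that wind around a point.

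To extract the leading term we use commuting transfer matrices, and several ideas are borrowed. Inhomogeneous transfer matrices were used to reach oblique directions in [12]. The Wiener–Hopf factorization is Baxter's [3], written as a nonlinear equation in the manner of [16]. The leading eigenvalue is identified by continuation from $q=\infty$, as in [10].

Section 1 collects known facts. Section 2 introduces the observable and the massive harmonic function. Theorems 1 and 2 are proved in Sections 3 and 4.

## 1. Basic facts about the model

### The random-cluster measure

On a finite graph, the critical measure gives to a configuration $\omega$ a probability proportional to $\sqrt q^{\,o(\omega)}q^{k(\omega)}$, where $o$ counts open edges and $k$ counts clusters. For a subgraph $G$ of $\mathbb Z^2$, this is the free measure $\phi^0_G$. We use the following standard properties [15].

- The measure $\phi^0_G$ satisfies the FKG inequality, increases with $G$, and converges to $\phi^0$.
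- Given the clusters of a set of sites, the remaining sites carry the free measure of the graph that they induce.
- Changing the state of one edge changes the probability by a bounded factor (finite energy).

For $q>4$, the radius of a cluster has exponential tails under $\phi^0$ [10]. The dual of $\phi^0$ is $\phi^1$, which has an infinite cluster. By supermultiplicativity, $\tau$ extends to a norm, and
$$\phi^0(u\leftrightarrow v)\le e^{-\tau(v-u)}.\tag{1.1}$$

### Loops and arrows

We give the site $(x_1,x_2)$ the *medial coordinates* $(x_1+x_2,\,x_2-x_1)$. The faces of the medial lattice are then the unit squares centered at the points $(i,j)\in\mathbb Z^2$. Black faces ($i+j$ even) are sites, white faces are dual sites, and medial vertices are edges. The neighbors of a site are at $(\pm1,\pm1)$ from it.

A configuration is encoded by the loops that separate its clusters from its dual clusters. Let $\ell(\omega)$ be their number. On a torus, Euler's formula shows that the probability of $\omega$ is proportional to $\sqrt q^{\,\ell(\omega)}$, up to a factor equal to $1$ or $q$.

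We recall the correspondence of Baxter, Kelland and Wu [4]. Fix $\varepsilon=\pm1$, orient the loops, and give weight $e^{\varepsilon\lambda/4}$ to each left turn and $e^{-\varepsilon\lambda/4}$ to each right turn. A contractible loop gets weight $e^{\varepsilon\lambda}$ if it is counterclockwise and $e^{-\varepsilon\lambda}$ otherwise. A noncontractible loop gets weight $1$.

Keeping only the arrows gives a six-vertex configuration. Call a vertex a *saddle* if its two incoming arrows are opposite each other. A saddle splits into two left turns or two right turns. Any other vertex splits uniquely, into one turn of each kind. For both values of $\varepsilon$, the arrows therefore have weight $(2\cosh\frac\lambda2)^{\#\text{saddles}}$.

### Commuting transfer matrices

Let $R(x)$ act on two spins $\pm$, with weight

- $1-tx$ if they are equal and unchanged,
- $x-t$ if they are different and unchanged,
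- $(1-t^2)\sqrt{x/t}$ if they are different and exchanged.

Thus $R(1)$ is proportional to the six-vertex weights above, and $R(t)$ is proportional to the transposition. Given $N=2M$, numbers $\xi_1,\dots,\xi_N>0$ and $y\in\mathbb R$, set
$$T(x)=\operatorname{tr}_0\big[\operatorname{diag}(e^y,e^{-y})_0\,R_{01}(x/\xi_1)\cdots R_{0N}(x/\xi_N)\big].$$
We restrict $T(x)$ to configurations with $M$ minus spins. Let $B(x)$ be the entry of $R_{01}\cdots R_{0N}$ in which spin $0$ enters as $-$ and leaves as $+$.

We need two algebraic facts [17, Chapters VI and VII]. First, the matrices $T(x)$ commute. Second, let $x_1,\dots,x_M$ be distinct nonzero numbers, and suppose that $Q(x)=\prod_k(x-x_k)$ divides
$$P(x)=e^{y}\prod_j(1-tx/\xi_j)\prod_k(x-t^2x_k)+e^{-y}\prod_j(x/\xi_j-t)\prod_k(t^2x-x_k).\tag{1.2}$$
Then the vector $\Psi=B(x_1)\cdots B(x_M)|+\cdots+\rangle$, which may vanish, satisfies
$$T(x)\Psi=\Lambda(x)\Psi,\qquad \Lambda:=(-t)^{-M}P/Q.\tag{1.3}$$

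If all $\xi_j\in(t,1/t)$, then $T(1)$ is nonnegative and irreducible. Its Perron–Frobenius vector is then an eigenvector of every $T(x)$. We call the eigenvalue $\Lambda^{\rm PF}_y(x)$. It is real analytic in all parameters.

## 2. Definition of the observable

By symmetry, we assume that $a_2\ge a_1\ge0$. The medial coordinates of $na$ are
$$b=(b_1,b_2)=n(a_1+a_2,\ a_2-a_1),$$
so that $b_1\ge b_2\ge0$ and $b_1\ge n$. We put $N=2M=b_1+b_2$. We regard $\tau$ as a function of geometric vectors, so that $\tau(b)=n\tau(a)$. Unless stated otherwise, constants do not depend on $n$, $L$ or $y$.

### Winding loops

For $L$ even, let $\phi_L$ be the critical measure on the torus with periods $b$ and $(0,L)$. Let $K$ be the number of loops of homotopy class $\pm b$. For $y\ge\lambda$, define
$$F_n(y):=\lim_{L\to\infty}\frac1L\log\phi_L\big[w^{K}\big],\qquad w:=\frac{\cosh y}{\cosh\lambda}\ge1 .$$
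To avoid questions of periodicity, $L$ runs through the multiples of $(2^N)!$.

**Lemma 2.1.** *Take $\xi_j=t^{1/2}$ for $j\le b_1$ and $\xi_j=t^{-1/2}$ for $j>b_1$. The limit above exists, is convex in $y$, and equals*
$$F_n(y)=\log\Lambda_y^{\rm PF}(\sqrt t)-\log\Lambda^{\rm PF}_\lambda(\sqrt t).$$

*Proof.* Let $\gamma$ be the closed path of faces that makes $b_1$ steps east and then $b_2$ steps north from the origin. An arrow crossing $\gamma$ has spin $+$ if it goes from the right of $\gamma$ to its left.

One row of $b_1$ vertices lies between $\gamma$ and $\gamma+(0,1)$. Its horizontal line starts with spin number $b_1+1$, meets the spins $b_1,\dots,1$, and ends as the new spin number $N$. The indices of the spins $b_1+2,\dots,N$ decrease by one. Up to a constant, this is the action of $T(\sqrt t)$, whose last $b_2$ factors are transpositions. (For $b_2=0$, the line closes on itself.)

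Up to a factor independent of $y$, the trace of $T(\sqrt t)^L$ is therefore the following six-vertex partition function $Z_L(y)$. The flux through $\gamma$ is required to vanish, and a flux $f$ through the vertical cycle receives the extra weight $e^{yf}$. In particular, $\log Z_L$ is convex.

Expand $Z_L(y)$ in loops, recalling that all noncontractible loops are parallel. A configuration with $K\ge1$ contributes $\sqrt q^{\,\ell}w^K$. If $K=0$, the constraint on $\gamma$ forces $f=0$, and the contribution lies between $0$ and $\sqrt q^{\,\ell}$. By finite energy, $\phi_L(K\ge1)$ is bounded below uniformly in $L$. Hence
$$Z_L(y)\asymp\phi_L[w^K]\sum_\omega\sqrt q^{\,\ell(\omega)},$$
with constants that may depend on $n$ but not on $L$.

Finally, $T(\sqrt t)$ is nonnegative and has a positive eigenvector, so its spectral radius is $\Lambda_y^{\rm PF}(\sqrt t)$. Along our values of $L$, the $L$-th root of the trace converges to this number. Dividing by the case $y=\lambda$ concludes the proof. $\square$

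### A massive harmonic function

The leading term of $F_n$ will be expressed through
$$g(x):=(-x)^{-1/2}\prod_{l\ge0}\frac{(1-t^{4l+1}x)(1-t^{4l+3}/x)}{(1-t^{4l+1}/x)(1-t^{4l+3}x)},\qquad U(x):=g(x/\sqrt t),\quad V(x):=g(x\sqrt t).$$
We use the same branch of $(-x)^{1/2}$ in all factors, positive for $x<0$. Products of an even number of factors are then single valued. The definition gives
$$g(t^2x)=g(1/x)=1/g(x),\qquad g(-1)=1,\qquad g(-1/t)=\mu.\tag{2.1}$$
Expanding the logarithm gives
$$\frac{xV'(x)}{V(x)}=-\sum_{k\in\mathbb Z}\frac{(\sqrt t/x)^k}{1+t^{2k}},\qquad t^{1/2}<|x|<t^{-3/2}.\tag{2.2}$$

**Lemma 2.2.** *(i) We have $|g|=1$ on the circles $|x|=1$ and $|x|=t^{-2}$, and $|g|<1$ between them. In particular, $\mu<1$ and $m<1$.*

*(ii) For each $\varrho\in(1,t^{-2})$, there is $c>0$ such that $|g(-\varrho e^{i\varphi})|\le g(-\varrho)e^{-c\varphi^2}$ for $|\varphi|\le\pi$.*

*(iii) We have $(U+U^{-1})(V+V^{-1})=4/m$.*

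*Proof.* On $|x|=1$, the numerator and the denominator in the product are conjugate. The other circle is handled by (2.1). Between the circles, $g$ has no pole and a single simple zero, at $1/t$. The maximum principle gives (i).

The function $v=\operatorname{Im}(xg'/g)$ is harmonic in the upper half of the annulus. It vanishes on the boundary, except at $1/t$, where it equals $\operatorname{Im}\frac{1/t}{x-1/t}+o(1)$. Hence $v<0$ inside. By Hopf's lemma, its normal derivative does not vanish on the negative axis. Since $-v$ is the angular derivative of $\log|g|$, this proves (ii).

Let $f=g+1/g$. Then $f(t^2x)=f(x)$, and the poles of $f$ are simple and located at the odd powers of $t$. Since $g(1)=\pm i$, the function $f$ vanishes at the even powers of $t$. Thus $f(x)f(tx)$ is holomorphic on $\mathbb C^*$ and invariant under $x\mapsto tx$, so it is constant. Its value at $-1$ is $2(\mu+\mu^{-1})$, which gives (iii). $\square$

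For a site $(j_1,j_2)$ with $j_1\ge0$, define
$$H(j_1,j_2):=-\frac1{\pi i}\oint_{|x|=t^{-1/2}}U^{j_1}V^{j_2}\,\frac{dV}V.\tag{2.3}$$
The circle may be replaced by $|x|=t^{-r}$ for any $r\in[\frac12,1]$, since no singularity is crossed.

**Lemma 2.3.** *The function $H$ is massive harmonic: for $j_1\ge1$,*
$$H(j_1,j_2)=\frac m4\sum H(j_1\pm1,j_2\pm1).$$
*Let $(W_k)$ be a simple random walk on the sites, and let $\zeta$ be its hitting time of the line $\{j_1=0\}$. Then*
$$H(u)=\mathbb E^u\big[m^\zeta\,\mathbf 1_{W_\zeta=0}\big].$$

*Proof.* The first claim follows from Lemma 2.2(iii). On the contour, $|V|=1$ and $|U|<1$, so $H$ is bounded. We have $H(0,0)=1$ by (2.2). For even $j_2\ne0$, we have $H(0,j_2)=0$ because the integrand is an exact differential. Optional stopping for the martingale $m^{k\wedge\zeta}H(W_{k\wedge\zeta})$ gives the representation. $\square$

Define
$$\sigma(a):=\max\{a_1z_1+a_2z_2:\ \cosh z_1+\cosh z_2\le2/m\}.$$
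At the maximum, $\sinh z_i=sa_i$. Theorem 1 is thus the statement $\tau=2\sigma$.

With $z=(X-Y,X+Y)$, we see that $n\sigma(a)$ is the maximum of $b_1X+b_2Y$ on the convex curve $\cosh X\cosh Y=1/m$. By Lemma 2.2, the point
$$X=-\log U(-t^{-r})>0,\qquad Y=-\log V(-t^{-r})\ge0$$
lies on this curve for every $r\in[\frac12,1]$. By (2.1), $Y=0$ when $r=\frac12$, and $Y=X$ when $r=1$. *From now on, we fix $r$ such that $\tanh Y/\tanh X=b_2/b_1$.* This value does not depend on $n$, and
$$b_1X+b_2Y=n\sigma(a).\tag{2.4}$$

**Lemma 2.4.** *As $n\to\infty$, we have $H(b)\asymp n^{-1/2}e^{-n\sigma(a)}$.*

*Proof.* By Lemma 2.3 and the strong Markov property, $H(b_1,\cdot)$ is the $b_1$-th convolution power of $H(1,\cdot)$. The two medial coordinates of the walk are independent, so
$$\sum_jH(1,j)e^{jY}=\mathbb E^{(1,1)}\big[(m\cosh Y)^\zeta\big]=\mathbb E^{(1,1)}\big[(\cosh X)^{-\zeta}\big]=e^{-X}.$$
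This identity holds at every point of the curve with $X>0$. Hence $e^{X+jY}H(1,j)$ is a probability distribution charging all odd integers, with exponential tails and mean $-dX/dY=b_2/b_1$.

By (2.4), $e^{n\sigma(a)}H(b)$ is the probability that a sum of $b_1$ independent variables with this law equals its mean. The local central limit theorem concludes the proof. $\square$

## 3. Proof of Theorem 1

We locate in two ways the value of $\kappa$ at which $F_n(\kappa n)$ starts to diverge.

- Step 1 shows, by percolation arguments, that it is $\tau(a)/2$.
- Step 2 shows that $F_n(y)$ is close to $\frac12e^yH(b)$ as long as $e^{y-n\sigma(a)}$ is small.
- Step 3 deduces by convexity that it is also $\sigma(a)$.

### Step 1: The threshold and the correlation length

**Lemma 3.1.** *If $0<\kappa<\tau(a)/2$, then $F_n(\kappa n)$ stays bounded. If $\kappa>\tau(a)/2$, then $F_n(\kappa n)\to\infty$.*

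*Proof.* Let $S$ be the planar graph induced by the sites of $[0,b_1)\times[0,L)$. The torus is obtained from $S$ by adding at most $L+b_1$ edges, which we call the *seam*. By finite energy,
$$C^{-(L+b_1)}\le\phi_L(\omega)/\phi_S^0(\omega|_S)\le C^{L+b_1}.\tag{3.1}$$
If $K\geq1$, the winding loops cut the torus into $K$ annuli, alternately primal and dual. Exactly $K/2$ clusters then contain a noncontractible circuit, and all their circuits have classes in $\mathbb Zb$.

*The upper bound.* Write $2\kappa=(1-\delta)\tau(a)$. Take one of these $K/2$ clusters, and contract each cluster of $\omega|_S$ inside it to a point. The resulting multigraph contains a simple cycle of nonzero class. This cycle alternates between seam edges and distinct clusters of $\omega|_S$, which it enters at sites $u_i$ and leaves at sites $v_i$. If $\tau_0$ is the norm of an edge, the triangle inequality gives
$$\tau(b)\le\sum_i\big(\tau(v_i-u_i)+\tau_0\big).$$

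Collect these pairs over the $K/2$ clusters. We obtain a family of pairs, connected in pairwise distinct clusters of $\omega|_S$, such that
$$w^K\le e^{(1-\delta)\tau(b)K/2}\le\prod_ie^{(1-\delta)\tau(v_i-u_i)+\tau_0}.$$
Revealing the clusters one at a time and using (1.1), a given family is connected in this way with $\phi^0_S$-probability at most $\prod_ie^{-\tau(v_i-u_i)}$. The $u_i$ are distinct endpoints of seam edges. Summing over families and using (3.1), we get
$$\phi_L[w^K]\le (2C)^{L+b_1}\Big(1+e^{\tau_0}\sum_ve^{-\delta\tau(v)}\Big)^{2(L+b_1)}.$$
This bounds $F_n(\kappa n)$ uniformly in $n$.

*The lower bound.* Choose $\delta>0$ with $2\kappa>\tau(a)+\delta$. Choose $n_0$ and a box $G$ such that $\phi^0_G(0\leftrightarrow n_0a)\ge e^{-n_0(\tau(a)+\delta)}$.

Let $d=2\lceil5\sqrt n\rceil$, and set $u_i=(0,id)$ and $v_i=u_i+b-(1,1)$. Let $S_i$ consist of the sites of $S$ within a large constant distance of the segment $[u_i,u_i+b]$, and $S_i^+$ of those within distance $\sqrt n$. We keep the indices for which $S_i^+$ stays away from the top and the bottom of $S$. Their number $k$ satisfies $k/L\to1/d$. The sets $S_i^+$ are pairwise nonadjacent.

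We chain translates of $G$ by FKG, and use finite energy at the two ends. This gives
$$\phi^0_{S_i}(u_i\leftrightarrow v_i)\ge c\,e^{-n(\tau(a)+\delta)}.$$

Under $\phi_S^0$, reveal the clusters of all the sites outside $\bigcup_iS_i^+$. For $n$ large, exponential decay and FKG show that they avoid every $S_i$ with probability at least $2^{-k}$. On this event, the remaining configuration dominates the product of the measures $\phi^0_{S_i}$. Thus, with probability at least $(\frac c2e^{-n(\tau(a)+\delta)})^k$, each $u_i$ is joined to $v_i$ by a cluster contained in $S_i^+$.

Open the $k$ seam edges from $v_i$ to $u_i+b\equiv u_i$, and close the others. Then $K\ge2k$. By (3.1),
$$F_n(\kappa n)\ge\frac{2\kappa n-n(\tau(a)+\delta)-C'}{d}-C',$$
which tends to infinity. $\square$

### Step 2: The leading term of the observable

**Proposition 3.2.** *There exist $\rho_0,c>0$ such that, for $n$ large and all $y\ge\lambda$ with $\rho:=e^{y-n\sigma(a)}\le\rho_0$,*
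$$F_n(y)=\tfrac12e^yH(b)+O\big(\rho^2n^{-1/2}+e^{-cn}\big).$$

We first construct a polynomial $Q$ dividing $P$, and then show that it gives the Perron–Frobenius eigenvalue. For the second part, the parameters need to vary.

Keep $b$ and $r$ fixed, call $t_0$ the true value of $t$, and fix $t_1\in(t_0,1)$. For $(t,\theta,y)\in(0,t_1)\times(-\frac14,\frac54)\times\mathbb R$, take
$$\xi_j=t^{\theta/2}\quad(j\le b_1),\qquad \xi_j=t^{-\theta/2}\quad(j>b_1).$$
Let $\mathcal A$ be the closed annulus between the circles $\Gamma_1=\{|x|=t^{3/4}\}$ and $\Gamma_2=\{|x|=t^{-r}\}$. Set
$$E(x)=e^y\prod_jg(x/\xi_j),\qquad \eta=\max\Big(\sup_{\Gamma_1}|1/E|,\ \sup_{\Gamma_2}|E|\Big).$$
The function $1/E$ is holomorphic near $\Gamma_1$, and $E$ is holomorphic near $\Gamma_2$.

Let $\alpha$ and $\beta$ be continuous functions on $\Gamma_1$ and $\Gamma_2$, with Laurent coefficients $\alpha_k$ and $\beta_k$. Define
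$$J(x)=\sum_{k\in\mathbb Z}\frac{t^{2|k|}}{1+t^{2|k|}}(\alpha_k-\beta_k)x^k.$$
The ratio of the two radii is at most $t^{-7/4}$. Hence $J$ is holomorphic near $\mathcal A$, and $|J|\le(\|\alpha\|_\infty+\|\beta\|_\infty)\sum_kt^{|k|/4}$ on $\mathcal A$. Consider the equations
$$\alpha=\log(1+e^J/E)\ \text{ on }\Gamma_1,\qquad\beta=\log(1+Ee^{-J})\ \text{ on }\Gamma_2.\tag{3.2}$$

There is $\eta_0>0$, depending only on $t_1$, such that for $\eta<\eta_0$ the right-hand side is a contraction of a fixed small ball for the supremum norm. The solution is holomorphic near the circles, and it satisfies, pointwise,
$$\alpha=E^{-1}(1+O(\eta)),\qquad\beta=E\,(1+O(\eta)).\tag{3.3}$$
After rescaling both circles to the unit circle, the implicit function theorem shows that the solution is real analytic in $(t,\theta,y)$ on the open set $\{\eta<\eta_0\}$.

**Lemma 3.3.** *If $\eta<\eta_0$, there are $x_1,\dots,x_M\in\mathcal A$ such that $Q$ divides $P$. In the interior of $\mathcal A$, the polynomial $\Lambda=(-t)^{-M}P/Q$ satisfies*
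$$\Lambda(x)=\Lambda_0(x)\exp\sum_{k\in\mathbb Z}\frac{\beta_k+t^{2k}\alpha_k}{1+t^{2k}}\,x^k,\tag{3.4}$$
*where $\Lambda_0$ does not depend on $y$.*

*Proof.* For a Laurent series $f$, let $f_+$ and $f_-$ be its parts with positive and negative powers. Put
$$A(x)=\prod_j(1-tx/\xi_j),\qquad D(x)=\prod_j(1-t\xi_j/x),\qquad\Xi=\prod_j\xi_j.$$
The function $A$ has no zero on or inside $\Gamma_1$, and $D$ has none on or outside $\Gamma_2$. On these two regions, respectively, define nonvanishing holomorphic functions $Q_+$ and $Q_-$ by $Q_+(0)=Q_-(\infty)=1$ and
$$Q_+(x)Q_+(t^2x)=A\,e^{\alpha_+-\beta_+},\qquad Q_-(x)Q_-(x/t^2)=D\,e^{\beta_--\alpha_-}.\tag{3.5}$$
This amounts to dividing the $k$-th coefficient of the logarithm of the right-hand side by $1+t^{2|k|}$. Set also $Q_0=(-1)^Me^{y}\,\Xi^{1/2}e^{(\alpha_0-\beta_0)/2}$.

The functions
$$P_1=e^yx^MA(x)Q_-(x/t^2),\qquad P_2=e^{-y}\Xi^{-1}x^{2M}D(x)\,Q_0\,Q_+(t^2x)$$
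are holomorphic near $\mathcal A$. When $\alpha$ and $\beta$ are replaced by $0$, the solutions of (3.5) are
$$Q_+^\circ(x)=\prod_{l\ge0}\frac{A(t^{4l}x)}{A(t^{4l+2}x)},\qquad Q_-^\circ(x)=\prod_{l\ge0}\frac{D(x/t^{4l})}{D(x/t^{4l+2})}.$$
Comparing with the definition of $g$, and then restoring $\alpha$ and $\beta$, we find
$$P_2/P_1=e^J/E.\tag{3.6}$$

By (3.2), the sum $P_1+P_2$ equals $P_1e^\alpha$ on $\Gamma_1$ and $P_2e^\beta$ on $\Gamma_2$. Its winding numbers on these circles are $M$ and $2M$. It therefore has exactly $M$ zeros $x_1,\dots,x_M$ in $\mathcal A$, counted with multiplicity. Write
$$Q=\prod_k(x-x_k)=\tilde Q_0\tilde Q_+=x^M\tilde Q_-,\qquad\tilde Q_+(0)=\tilde Q_-(\infty)=1.$$
Then $P_1+P_2=x^MQe^f$, with $f$ holomorphic near $\mathcal A$. We compare the Laurent series of the logarithms, first on $\Gamma_1$ and then on $\Gamma_2$:
$$e^{f_+}\tilde Q_+=Ae^{\alpha_+},\qquad e^{f_-}=Q_-(x/t^2)e^{\alpha_-},\qquad e^{f_0}\tilde Q_0=e^{y+\alpha_0},$$
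$$e^{f_+}=Q_+(t^2x)e^{\beta_+},\qquad e^{f_-}\tilde Q_-=De^{\beta_-},\qquad e^{f_0}=e^{-y+\beta_0}\,\Xi^{-1}Q_0.$$

Eliminating $f$ and using (3.5) gives $\tilde Q_\pm=Q_\pm$ and $\tilde Q_0=Q_0$. Hence $P_1+P_2$ is the polynomial $P$ of (1.2), and $Q$ divides it. Substituting the values of $f_+$, $f_-$ and $f_0$ in $\Lambda=(-t)^{-M}x^Me^f$ gives (3.4), with
$$\Lambda_0(x)=t^{-M}\Xi^{-1/2}x^MQ_+^\circ(t^2x)Q_-^\circ(x/t^2).\qquad\square$$

**Lemma 3.4.** *Let $n$ be large, $t=t_0$ and $\theta=1$. Let $y\ge0$ satisfy $\rho=e^{y-n\sigma(a)}<\eta_0$. Then $\eta<\eta_0$ and $\Lambda(\sqrt t)=\Lambda^{\rm PF}_y(\sqrt t)$.*

*Proof.* We first join these parameters to small values of $t$ inside $\{\eta<\eta_0\}$. The supremum of $|g|$ over $t^{-1/2}\le|x|\le t^{-7/4}$ is continuous in $t$, is smaller than $1$, and tends to $0$ with $t$. It is thus at most some $\vartheta<1$ for all $t\le t_0$. By (2.1) and Lemma 2.2(i), for $t\le t_0$ and $\theta\in[0,1]$,
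$$\sup_{\Gamma_1}|1/E|\le e^{-y}\vartheta^{b_1},\qquad\sup_{\Gamma_2}|E|\le e^y\vartheta^{b_1}.\tag{3.7}$$

For $t=t_0$ and $\theta=1$, we have $E=e^yU^{b_1}V^{b_2}$. Lemma 2.2 and (2.4) then give the sharper bound
$$|E(-t^{-r}e^{i\varphi})|\le\rho\,e^{-cn\varphi^2},\qquad|\varphi|\le\pi.\tag{3.8}$$
For $n$ large, we may therefore decrease $y$ to $0$, then $\theta$ to $0$, and then $t$ toward $0$, while keeping $\eta<\eta_0$. By analyticity, it suffices to prove the identity near one point $(t,0,0)$ with $t$ small.

Fix $n$, take $\theta=y=0$, and let $t\to0$. Then $\eta\to0$, $J\to0$, and $1/E\to(-x)^M$ locally uniformly in $\mathbb C^*$. By (3.6) and Hurwitz's theorem, the $x_k$ converge to the $M$ solutions of $(-x)^M=-1$. In particular, they are distinct.

Next we check that $\Psi\neq0$. Consider its coefficient on the configuration with minus spins at $1,3,\dots,2M-1$. This is a partition function with $M$ rows, the $k$-th of which takes $k-1$ minus spins to $k$. That row contains at most $2k-1$ exchanges, with equality exactly when the old and new positions strictly interlace. Only one pattern achieves equality in every row, since the positions before the last row must be $2,4,\dots,2M-2$, and so on. An exchange has modulus $(1+o(1))t^{-1/2}$, and the other weights have modulus $1+o(1)$. The coefficient thus has modulus $(1+o(1))t^{-M^2/2}$.

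By (1.3), $\Lambda(1)$ is an eigenvalue of $T(1)$, and (3.4) gives $t^M\Lambda(1)\to1$. On the other hand, $t^MT(1)$ converges to the matrix that exchanges the two alternating configurations and annihilates the others. This matrix has spectral radius $1$, and $1$ is a simple eigenvalue of it. For small $t$, it follows that $\Lambda(1)$ is the Perron–Frobenius eigenvalue, and that $\Psi$ is its eigenvector.

These properties persist in a neighborhood of $(t,0,0)$. There, (1.3) gives $\Lambda=\Lambda_y^{\rm PF}$. $\square$

*Proof of Proposition 3.2.* Take $t=t_0$, $\theta=1$ and $\rho_0=\eta_0/2$. We evaluate the sum in (3.4) at $x=\sqrt t$, which lies in the interior of $\mathcal A$.

By (3.3) and (3.7), the terms involving $\alpha$ contribute $O(e^{-cn})$. By (2.2), the terms involving $\beta$ contribute
$$-\frac1{2\pi i}\oint_{\Gamma_2}\beta\,\frac{dV}V=\frac12e^yH(b)+O\Big(\eta\oint_{\Gamma_2}|E|\,|dx|\Big).$$
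Here we used (3.3) and (2.3). By (3.7) and (3.8), we have $\eta\le\rho+e^{-cn}$, and the last integral is $O(\rho n^{-1/2})$.

For $y=\lambda$, the whole sum is $O(e^{-cn})$. Since $\Lambda_0$ does not depend on $y$, Lemmas 2.1 and 3.4 give the result. $\square$

### Step 3: Comparing the two thresholds

If $0<\kappa<\sigma(a)$, Proposition 3.2 and Lemma 2.4 show that $F_n(\kappa n)\to0$. By Lemma 3.1, $\kappa\le\tau(a)/2$. Hence $\sigma(a)\le\tau(a)/2$.

For the converse, fix a small $\rho>0$ and set $y_n=n\sigma(a)+\log\rho$. The same two results give, for $n$ large,
$$F_n(y_n)-F_n(y_n-1)\ge(c\rho-C\rho^2)n^{-1/2}-Ce^{-cn}\ge c'n^{-1/2}.$$
Let $\kappa>\sigma(a)$. Since $F_n$ is convex and nonnegative,
$$F_n(\kappa n)\ge c'n^{-1/2}(\kappa n-y_n)\longrightarrow\infty.$$
By Lemma 3.1, $\kappa\ge\tau(a)/2$. Hence $\tau(a)=2\sigma(a)$, which is Theorem 1. $\square$

## 4. Proof of Theorem 2

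We now consider the loops that wind around a point. Under $\phi^0$ and $\phi^1$, all loops are finite, and the number $\mathcal N$ of loops surrounding the origin is integrable.

Sample $\phi^i$, and orient each loop independently, counterclockwise with probability $e^{\varepsilon\lambda}/\sqrt q$. Let $\nu^{i,\varepsilon}$ be the law of the arrows. Define the height $h^{i,\varepsilon}$ of a face as the number of counterclockwise loops around it minus the number of clockwise ones. These fields are stationary and ergodic under the translations of the primal lattice. The arrows determine the height up to an additive constant.

Changing the sign of $\lambda$ is the idea behind [20], and the next lemma is essentially contained in the work of Glazman and Peled [14]. We include a proof of the form that we need. Our observation is that it determines the law of the height.

**Lemma 4.1.** *We have $\nu^{1,+}=\nu^{0,-}$, and the fields $h^{1,+}$ and $1+h^{0,-}$ have the same law. Moreover, in each of the four models, given the arrows, a saddle is split into two left turns with probability $e^{\varepsilon\lambda/2}/(2\cosh\frac\lambda2)$.*

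*Proof.* Consider the six-vertex measure on a square torus of even side. Split its saddles independently according to the rule in the statement. By Section 1, the resulting configuration $\omega$ has weight $\sqrt q$ per contractible loop and $2$ per noncontractible loop. Take a local limit along a common subsequence for $\varepsilon=\pm1$.

The limit of $\omega$ is translation invariant and has finite energy, so it has at most one infinite cluster [8]. For every edge $e$, almost surely, either the endpoints of $e$ are connected off $e$, or those of the dual edge are dual-connected off it. Both events are witnessed in a finite box. On the torus, opening $e$ in the first case, or closing it in the second, creates one contractible loop and preserves the number of noncontractible ones. The limit therefore has the conditional probabilities of the critical random-cluster model, and is a Gibbs measure.

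Glazman and Manolescu [13] proved that every random-cluster Gibbs measure on $\mathbb Z^2$ with $q\ge1$ is a mixture of the free and wired measures. By self-duality, our limit is $\frac12(\phi^0+\phi^1)$, with its loops oriented as above. The splitting rule holds given the arrows and all the other edges. These edges determine the phase, so the rule holds in each phase.

The law of the arrows does not depend on $\varepsilon$, so
$$\nu^{0,+}+\nu^{1,+}=\nu^{0,-}+\nu^{1,-}.$$
By ergodicity, $\nu^{1,+}=\nu^{i,-}$ for some $i\in\{0,1\}$. By the ergodic theorem, the arrows determine $h-\mathbb E[h(0)]$. Hence $h^{1,+}$ has the law of $h^{i,-}+c$, where
$$c=\mathbb E[h^{1,+}(0)]-\mathbb E[h^{i,-}(0)]=\big(\phi^1[\mathcal N]+\phi^i[\mathcal N]\big)\tanh\lambda>0.$$

It follows that $h^{1,+}=c$ along an infinite primal path if $i=1$, and along an infinite dual path if $i=0$. But under $\phi^1$, every finite set is surrounded by a circuit of the infinite cluster, on which $h^{1,+}=0$. An infinite primal path meets such a circuit, so $i=1$ is impossible. An infinite dual path crosses one. Since the heights of adjacent faces differ by $1$, we get $c=1$. $\square$

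**Lemma 4.2.** *The variable $h:=h^{1,+}(0)$ is even, and $\mathbb P(h=k)$ is proportional to $t^{k(k-1)}$ for $k\in2\mathbb Z$.*

*Proof.* Under $\phi^1$, the number $\mathcal N$ is even, and hence so is $h$.

Given $\mathcal N$, the height is a sum of independent signs with weights $e^{\pm\lambda}$. Thus $e^{-\lambda k}\mathbb P(h=k)$ is an even function of $k$. By Lemma 4.1, the same argument applied to $h^{0,-}$ shows that $e^{\lambda(k-1)}\mathbb P(h=k)$ is an even function of $k-1$.

Consequently, $e^{\lambda k(k-1)}\mathbb P(h=k)$ is invariant under both $k\mapsto-k$ and $k\mapsto2-k$. It is therefore constant on $2\mathbb Z$. $\square$

*Proof of Theorem 2.* Put $x=t^2$. We use the classical identities of Gauss and Jacobi, with sums over $j\in\mathbb Z$ and products over $j\ge1$:
$$\sum x^{2j^2-j}=\prod\frac{1-x^{2j}}{1-x^{2j-1}},\qquad\sum(-1)^jx^{2j^2}=\prod\frac{1-x^{2j}}{1+x^{2j}},\qquad\sum(1-4j)x^{2j^2-j}=\prod(1-x^j)^3.$$

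*The magnetization.* Conditioning on $\mathcal N$ and using Lemma 4.2, we get, for all $y\in\mathbb C$,
$$\phi^1\Big[\Big(\frac{\cosh y}{\cosh\lambda}\Big)^{\mathcal N}\Big]=\mathbb E\big[e^{(y-\lambda)h}\big]=\frac{\sum x^{2j^2}e^{2jy}}{\sum x^{2j^2-j}}.$$
At $y=i\pi/2$, the left-hand side is $\phi^1(\mathcal N=0)=\phi^1(0\leftrightarrow\infty)$. The right-hand side is $\prod(1-x^{2j-1})/(1+x^{2j})$.

*The latent heat.* By Lemma 4.1, both $\phi^1$ and $\phi^0$ arise from arrows with law $\nu^{1,+}$, split with $\varepsilon=+1$ and $\varepsilon=-1$, respectively. At the medial vertex of $e$, let $\Delta$ be the mean height of the two white faces minus that of the two black faces.

If this vertex is not a saddle, then $\Delta=0$ and the arrows determine the state of $e$. At a saddle, $\Delta=\pm1$. The edge is open when both strands turn around the white faces, and these are left turns exactly when $\Delta=1$. The edge is thus open with probability $e^{\varepsilon\lambda\Delta/2}/(2\cosh\frac\lambda2)$. It follows that
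$$\phi^1(e\text{ open})-\phi^0(e\text{ open})=\tanh(\lambda/2)\,\mathbb E[\Delta].$$

By duality, the value of $h^{0,-}$ at a white face has the law of $-h$. By Lemma 4.1, the value of $h^{1,+}$ at a white face then has the law of $1-h$. Therefore
$$\mathbb E[\Delta]=\mathbb E[1-2h]=\frac{\sum(1-4j)x^{2j^2-j}}{\sum x^{2j^2-j}}=\prod_{j\ge1}\Big(\frac{1-x^j}{1+x^j}\Big)^2=\prod_{j\ge1}\tanh^2(j\lambda).\qquad\square$$
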